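# The Cauchy–Riemann equation on pseudoconvex domains of finite type. Failure of uniform estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a bounded pseudoconvex domain in $\mathbb C^3$ with smooth real-algebraic boundary, hence of finite type, on which $\bar\partial u=f$ has no sup-norm estimate. More generally, for $(0,q)$-forms in $\mathbb C^n$, $1\le q\le n-2$, and $p>2$, the loss of derivatives in $L^p$ on such domains can be arbitrarily close to $(n-1-q)(\frac12-\frac1p)$. For $q=1$, $p=\infty$ we prove that this number is exact among strictly star-shaped domains defined by sums of squares. We also give a domain of finite type whose Bergman and Szegő projections are unbounded on $L^p$ for every $p\ne2$.

# 0 Introduction

## 0.1 Preface

Let $\Omega\Subset\mathbb C^n$ be pseudoconvex with smooth boundary. We study the equation
$$\bar\partial u=f,\tag{0.1.1}$$
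where $f$ is a $\bar\partial$-closed $(0,q)$-form. It is solvable in $L^2$ [Hö], with a gain of regularity if $\Omega$ has finite type [Koh, DF, Ca]. A long-standing question is whether finite type also guarantees a bounded, or even Hölder continuous, solution for bounded $f$. The same question is asked for $L^p$.

The answer is positive for:

- strictly pseudoconvex domains [GL, Hen, Ke];
- finite type in $\mathbb C^2$ [FK, R, CNS];
- convex domains of finite type [DFF, Cu].

Hölder estimates are also known under finite type when the Levi form is diagonalizable [FKM] or has comparable eigenvalues [Koe]. The counterexamples of Sibony [S], Fornæss–Sibony [FoS] and Berndtsson [B1] have points of infinite type.

The situation for the Bergman projection is similar. It is bounded on $L^p$, $1<p<\infty$, under finite type in $\mathbb C^2$ [NRSW], in the convex case [MS] and in the locally diagonalizable case [CD]. Boundedness fails on worm domains [BS], which have infinite type.

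We show that finite type is not sufficient in dimension three and higher.

1. On the domain
$$\Omega_*=\{|w|^2+|z_1^4-z_2^4|^2+|z_1|^{18}+|z_2|^{18}<1\}\subset\mathbb C^3\tag{0.1.2}$$
there is a closed $(0,1)$-form, continuous up to the boundary, for which (0.1.1) has no bounded solution (Theorem 1.3.1).
2. Let $1\le q\le n-2$, $2<p\le\infty$ and $0\le s<(n-1-q)(\frac12-\frac1p)$. On a suitable real-algebraic domain there are data in $W^{s,p}$ with no solution in $L^p$ (Theorem 2.4.1).
3. For $q=1$, $p=\infty$ the threshold $\frac12(n-2)$ is exact in the class of domains described in Section 0.2 (Theorem 3.4.1 and Corollary 3.4.2).
4. On a real-algebraic pseudoconvex Reinhardt domain in $\mathbb C^3$, the Bergman and Szegő projections are unbounded on $L^p$ for all $p\neq2$ (Theorem 4.2.1).

**Remark 0.1.1.** Sup-norm and Hölder estimates for all bounded pseudoconvex domains in $\mathbb C^3$ with real-analytic boundary are asserted in [GSS]. Theorem 1.3.1 contradicts that assertion. We have not located the step of [GSS] that fails. For this reason Chapter 1 is elementary, has explicit constants, and is independent of the other chapters.

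## 0.2 Assumptions

All our domains are non-empty, bounded, and of the form
$$\Omega=\{z\in\mathbb C^n:\ |F(z)|<1\},\qquad F:\mathbb C^n\to\mathbb C^N\ \text{a polynomial map},\quad n\ge3.\tag{0.2.1}$$
We assume that
$$\frac{d}{d\tau}|F(\tau z)|^2\Big|_{\tau=1}>0\qquad\text{whenever } |F(z)|=1 .\tag{0.2.2}$$
Then $\Omega$ is strictly star-shaped about $0$, its boundary is smooth and real-algebraic, and its defining function $|F|^2-1$ is plurisubharmonic. A bounded pseudoconvex domain with real-analytic boundary has finite type [DF, DA]. In our examples every component of $F$ is homogeneous of positive degree, so (0.2.2) holds.

We put $m=n-1$. The pointwise norm $|f|$ of a form is the Euclidean norm of its coefficients, and $\operatorname{mes}$ is Lebesgue measure. We write $W^{s,p}$ for the Sobolev–Slobodetskii spaces on $\Omega$, with $W^{s,\infty}$ understood as $C^s(\overline\Omega)$. Positive constants $c,C$ do not depend on the parameters $k$ and $t$ below.

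## 0.3 Canonical form

This section explains the idea and is not used in the proofs.

Let $\Omega=\{(z,w):|w|^2+\phi(z)<1\}$. On forms $w^kg(z)$, equation (0.1.1) becomes a $\bar\partial$-equation in $z$ with a weight close to $e^{-k\phi}$. The corresponding Laplacian is a Schrödinger–Pauli operator with the strong magnetic field $k\,i\partial\bar\partial\phi$. This correspondence is standard [FoS, B1, FuS]. Strict pseudoconvexity means that the field has full rank.

Our construction resembles Ivrii's treatment [I] of fields of non-full rank, whose terminology we borrow. The kernel of such a field is tangent to a foliation. The operator reduces to harmonic oscillators across the leaves and a field-free operator along them. Near a further drop of rank, one works in balls whose radius is set by the weakest oscillator.

Take $\phi=|P|^2$, where $P:\mathbb C^m\to\mathbb C^l$ is homogeneous and $l<m$. The leaves are the level sets of $P$. The oscillators confine everything to the tube $|P|\lesssim k^{-1/2}$, but nothing is damped along the leaves. The tube is thick in an *inner zone* near the vertex of the cone $P=0$, and thin in an *outer zone* far from the vertex.

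We place the data in the inner zone and test the solution in the outer zone. The two $L^2$ norms are compatible, as they must be. Since the volumes of the zones are very different, the $L^p$ norms are not. Adding $|z|^{2M}$ to $\phi$ restores finite type and shortens the leaves only by the factor $k^{-1/2M}$.

## 0.4 Plan of the paper

Chapter 1 treats the domain (0.1.2). Chapter 2 gives lower bounds for the loss of derivatives in all dimensions. Chapter 3 gives the matching upper bound, using a canonical form with one free complex variable. Chapter 4 deals with the Bergman and Szegő projections.

# 1 Pilot model

In this chapter $z\in\mathbb C^2$, $P=z_1^4-z_2^4$, and $k\ge6$ is an integer.

## 1.1 Data

Put $\rho=k^{-1/8}$ and
$$v_k(z)=\frac{z_1^3\bar z_2+z_2^3\bar z_1}{|z|^2+\rho^2},\qquad f_k=\bar\partial(w^kv_k)=w^k\,\bar\partial v_k .\tag{1.1.1}$$
The form $f_k$ is $\bar\partial$-closed and real-analytic on $\mathbb C^3$.

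**Proposition 1.1.1.** *We have $\sup_{\Omega_*}|f_k|\le2k^{-1/8}$.*

*Proof.* Direct differentiation gives
$$\bar\partial v_k=\frac{P\,(\bar z_1d\bar z_2-\bar z_2d\bar z_1)+\rho^2\,(z_2^3d\bar z_1+z_1^3d\bar z_2)}{(|z|^2+\rho^2)^2}.$$
Since $|P|\le|z|^4$ and $\rho|z|^3\le(|z|^2+\rho^2)^2$, we get $|\bar\partial v_k|\le|P|^{1/4}+\rho$. On $\Omega_*$ we have $|w|^k\le e^{-k|P|^2/2}$. It remains to apply $x^{1/8}e^{-x/2}\le1$ with $x=k|P|^2$. ∎

## 1.2 Test functional

Testing a solution on boundaries of analytic discs is a classical device [Ke, S]. Here we combine four discs with a common centre.

Put $r=k^{-1/18}$ and $w_k=(1-3/k)^{1/2}$. For $\omega^4=1$ and $|w|=w_k$, the closed disc $\{(\zeta,\omega\zeta,w):|\zeta|\le r\}$ lies in $\Omega_*$. Indeed, $P$ vanishes on it, and $w_k^2+2r^{18}<1$. Define
$$\Lambda_k(u)=\frac14\sum_{\omega^4=1}\frac{\omega}{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}e^{-2i\vartheta-ik\varphi}\,u(re^{i\vartheta},\omega re^{i\vartheta},w_ke^{i\varphi})\,d\vartheta\,d\varphi .\tag{1.2.1}$$
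Clearly $|\Lambda_k(u)|\le\sup_{\Omega_*}|u|$.

**Proposition 1.2.1.**

*(i) If $H$ is holomorphic in $\Omega_*$, then $\Lambda_k(H)=0$.*

*(ii) $\Lambda_k(w^kv_k)\ge\frac1{12}k^{-1/9}$, and $\Lambda_k(w^{k'}v_{k'})=0$ for $k'\neq k$.*

*Proof.* (i) Fix $w$. Let $c_0z_1^2+c_1z_1z_2+c_2z_2^2$ be the quadratic part of the Taylor series of $H(\cdot,w)$ at $z=0$. Cauchy's formula on each disc gives
$$\frac1{2\pi}\int_0^{2\pi}e^{-2i\vartheta}H(re^{i\vartheta},\omega re^{i\vartheta},w)\,d\vartheta=r^2(c_0+c_1\omega+c_2\omega^2).$$
Now use $\sum_\omega\omega^j=0$ for $j=1,2,3$.

(ii) Since $\omega^3=\bar\omega$,
$$v_k(re^{i\vartheta},\omega re^{i\vartheta})=\frac{2\bar\omega\, r^4e^{2i\vartheta}}{2r^2+\rho^2}.$$
Hence $\Lambda_k(w^kv_k)=2w_k^kr^4/(2r^2+\rho^2)$. Here $\rho\le r$, and $w_k^k\ge\frac18$ for $k\ge6$. This gives the lower bound. For $k'\ne k$ the integral in $\varphi$ vanishes. ∎

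## 1.3 Main theorem

**Theorem 1.3.1.**

*(i) Every solution of $\bar\partial u=f_k$ in $\Omega_*$ satisfies*
$$\sup_{\Omega_*}|u|\ge\tfrac1{24}\,k^{1/72}\sup_{\Omega_*}|f_k| .\tag{1.3.1}$$

*(ii) There is a $\bar\partial$-closed $(0,1)$-form $f\in C(\overline\Omega_*)\cap C^\infty(\Omega_*)$ for which (0.1.1) has no bounded solution.*

*Proof.* (i) The function $u-w^kv_k$ is holomorphic. Apply Propositions 1.1.1 and 1.2.1.

(ii) Let $k$ run over the numbers $2^j$, $j\ge3$, and put $U=\sum_kk^{17/144}w^kv_k$. Each derivative of $v_k$ grows at most polynomially in $k$, and $\sup|w|<1$ on compact subsets of $\Omega_*$. So the series converges in $C^\infty(\Omega_*)$.

By Proposition 1.1.1, the series $f=\bar\partial U=\sum_k k^{17/144}f_k$ converges uniformly on $\overline\Omega_*$. If $\bar\partial u=f$, then $\Lambda_k(u)=\Lambda_k(U)\ge\frac1{12}k^{1/144}$ for all these $k$. Hence $u$ is unbounded. ∎

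**Remark 1.3.2.** The sup-norm estimate fails for the tangential operator $\bar\partial_b$ as well. Take $w_k=(1-2/k)^{1/2}$, so that the tori in (1.2.1) lie in $\partial\Omega_*$. A continuous solution of $\bar\partial_bu=\bar\partial_b(w^kv_k)$ differs from $w^kv_k$ by a continuous CR function. By the Hartogs–Bochner theorem, this function extends continuously to a holomorphic function in $\Omega_*$. The proof of Proposition 1.2.1 then applies unchanged.

# 2 General case: lower bounds

## 2.1 Framework

Let $1\le q\le n-2$. Put $l=m-q\ge1$, and fix an integer $\nu\ge2m$. For $z\in\mathbb C^m$ let
$$P=(P_1,\dots,P_l),\qquad P_j(z)=\sum_{a=1}^m a^j z_a^\nu,\qquad D=l\nu-m,$$
$$\Omega_\nu=\{(z,w):\ |w|^2+|P(z)|^2+|z|^{2\nu^2}<1\}.\tag{2.1.1}$$
Note that $D\ge q$. The function $|z|^{2\nu^2}$ is a sum of squared moduli of monomials, so $\Omega_\nu$ satisfies (0.2.1)–(0.2.2).

All $l\times l$ minors of the matrix $(a^j)$ are non-zero. So a point $z\ne0$ with $P(z)=0$ has more than $l$ non-zero coordinates, and $dP$ has rank $l$ there. Consequently
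$$\operatorname{mes}\{\tfrac12\le|z|\le1,\ |P(z)|\le\varepsilon\}\le C\varepsilon^{2l}.\tag{2.1.2}$$

Choose $e\neq0$ with $P(e)=0$, and a linear function $\lambda$ with $\lambda(e)=1$. By Euler's identity, $e$ lies in the kernel of $dP(e)$. Hence $x=P|_{\{\lambda=1\}}$ has rank $l$ at $e$. Complete $x$ by functions $y=(y_1,\dots,y_{q-1})$ to a holomorphic chart of the hyperplane $\{\lambda=1\}$, centred at $e$, with range $\{|x|<3c_0,\ |y|<3c_0\}$ for a small $c_0$.

Extend $x$ and $y$, homogeneously of degree zero, to the complex cone over this chart. On that cone $(\lambda,x,y)$ are coordinates, $|z|\asymp|\lambda|$, and $P=\lambda^\nu x$.

We write $dz$, $dP$, $dx$, $dy$ for the wedge products of the differentials of all components. By homogeneity, $dz=\lambda^{m-1}\mathcal J(x,y)\,d\lambda\wedge dx\wedge dy$, with $\mathcal J$ holomorphic and nowhere zero. Therefore
$$dz=\mathcal J\,\lambda^{-D}\,\frac{d\lambda}{\lambda}\wedge dP\wedge dy .\tag{2.1.3}$$
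If $q=1$, everything involving $y$ is omitted.

For large integers $k$ we use three scales:
$$t=k^{-1/2},\qquad \rho=k^{-1/(2\nu)},\qquad r=k^{-1/(2\nu^2)}.\tag{2.1.4}$$
Both $\rho/r$ and $t/r^\nu$ tend to $0$. The inner zone is $|z|\asymp\rho$ and the outer zone is $|z|\asymp r$.

## 2.2 Inner zone

Choose $\alpha\in C_0^\infty(\{|x|<2c_0\})$ equal to $1$ for $|x|\le c_0$. Choose a non-zero, non-negative $\beta\in C_0^\infty(\{|y|<2c_0\})$. The $(0,q-1)$-form
$$v=\lambda^D\mathcal J^{-1}\alpha(x)\beta(y)\,d\bar y,$$
extended by zero, is smooth on $\mathbb C^m\setminus0$. Its coefficients in the coordinates $z$ are positively homogeneous of degree $D-q+1$. Since $\bar\partial\beta\wedge d\bar y=0$, only $\bar\partial\alpha$ contributes to $\bar\partial v$. Hence
$$|P(z)|\ge c|z|^\nu\qquad\text{on }\operatorname{supp}\bar\partial v .\tag{2.2.1}$$

Let $\eta$ be smooth, with $\eta=0$ for $|z|\le1$ and $\eta=1$ for $|z|\ge2$. In this chapter we put
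$$v_k=\eta(z/\rho)\,v,\qquad f_k=w^k\,\bar\partial v_k .$$
Then $f_k$ is a smooth $\bar\partial$-closed $(0,q)$-form on $\mathbb C^n$.

**Proposition 2.2.1.** *For $s\ge0$, $2\le p\le\infty$ and large $k$,*
$$\|f_k\|_{W^{s,p}(\Omega_\nu)}\le Ck^{s-1/p}\rho^{D-q}.\tag{2.2.2}$$

*Proof.* On the support of $\bar\partial v_k$ we have $|z|\ge\rho\ge k^{-1}$. Therefore
$$|\nabla^j\bar\partial v_k|\le C|z|^{D-q-j}\le Ck^j|z|^{D-q}.$$
By (2.2.1), at each point of this support either $|z|\le2\rho$ or $k|P|^2\ge c(|z|/\rho)^{2\nu}$. On $\Omega_\nu$ we have $|w|^{k-j}\le e^{-k|P|^2/4}|w|^{k/4}$ for $k\ge4j$. It follows that
$$|\nabla^jf_k|\le C_jk^j\rho^{D-q}|w|^{k/4}.$$
Integration gives (2.2.2) for integer $s$. The interpolation inequality $\|f\|_{W^{s,p}}\le C\|f\|_{L^p}^{1-s/j}\|f\|_{W^{j,p}}^{s/j}$, $j>s$, gives the remaining cases. ∎

## 2.3 Outer zone

Choose $\chi\in C_0^\infty(\{|z|<1\})$ equal to $1$ for $|z|\le\frac12$. Choose non-zero, non-negative test functions $\theta$ in the unit ball of $\mathbb C^l$ and $\kappa$ in the interval $(3,4)$. Define the $(n,n-q)$-form
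$$\Xi_k=\chi(z/r)\,\theta(P/t)\,\kappa\bigl(k(1-|w|^2)\bigr)\,w^{-k}\;dz\wedge d\bar P\wedge dw\wedge d\bar w .\tag{2.3.1}$$
On its support $|w|^2+|P|^2+|z|^{2\nu^2}\le1-1/k$. So $\Xi_k$ is compactly supported in $\Omega_\nu$.

Because of the factor $d\bar P\wedge d\bar w$, only the cut-off $\chi(z/r)$ contributes to $\bar\partial\Xi_k$. Thus $\bar\partial\Xi_k$ is supported in the outer zone.

**Proposition 2.3.1.** *For large $k,k'$ and $1\le p'\le2$,*
$$\int f_{k'}\wedge\Xi_k=0\quad(k'\ne k),\qquad \Bigl|\int f_k\wedge\Xi_k\Bigr|\ge ck^{-1-l},\tag{2.3.2}$$
$$\|\bar\partial\Xi_k\|_{L^{p'}}\le Cr^{-D}k^{-(1+l)/p'}.\tag{2.3.3}$$

*Proof.* The integral of $f_{k'}\wedge\Xi_k$ is the product of an integral in $w$ and an integral in $z$. The first vanishes for $k'\neq k$ and has modulus $c/k$ for $k'=k$. By Stokes' theorem, for $k'=k$ the second equals
$$\pm\int v_k\wedge\bar\partial\bigl(\chi(z/r)\bigr)\wedge\theta(P/t)\,dz\wedge d\bar P .$$
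On the support of this integrand, $r/2\le|z|\le r$ and $|x|\le Ct/r^\nu$. So $\eta(z/\rho)=\alpha(x)=1$ there for large $k$. By (2.1.3) the integral becomes
$$\pm\int\beta(y)\,\theta(P/t)\;\bar\partial\bigl(\chi(z/r)\bigr)\wedge\frac{d\lambda}\lambda\wedge dP\wedge d\bar P\wedge dy\wedge d\bar y .$$

Use the coordinates $(\lambda,P,y)$ on the region $\{C_1^{-1}r\le|\lambda|\le C_1r,\ |P|\le t,\ |y|\le2c_0\}$, with $C_1$ large. For fixed $(P,y)$, the function $\chi(z/r)$ equals $1$ on the inner circle and $0$ on the outer one. So the integral in $\lambda$ is $\pm2\pi i$. The remaining integral has modulus $ct^{2l}=ck^{-l}$. This proves (2.3.2).

Next, $|w|^{-k}\le C$ on the support of $\Xi_k$, so
$$|\bar\partial\Xi_k|\le Cr^{-1}r^{l(\nu-1)}=Cr^{D+q-1}\le Cr^D .$$
By (2.1.2) and scaling, the support of $\bar\partial\Xi_k$ has measure at most
$$Ck^{-1}r^{2m}(t/r^\nu)^{2l}=Ck^{-1-l}r^{-2D}.$$
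Since $r\le1$, these two bounds give (2.3.3). ∎

## 2.4 Main theorem

**Theorem 2.4.1.** *Let $1\le q\le n-2$, $2<p\le\infty$ and*
$$0\le s<s_\nu:=(n-1-q)\Bigl(\frac12-\frac1p\Bigr)-\frac{n-1}{\nu}.\tag{2.4.1}$$
*Then there is a $\bar\partial$-closed $(0,q)$-form $f\in W^{s,p}(\Omega_\nu)\cap C^\infty(\Omega_\nu)$ for which (0.1.1) has no solution in $L^p(\Omega_\nu)$.*

*In particular, for each $p>2$ the $L^p$ estimate fails on $\Omega_\nu$ when $\nu$ is large.*

*Proof.* For $k=2^j$ with $j\ge j_0$, put $a_k=j^{-2}k^{1/p-s}\rho^{q-D}$ and $f=\sum a_kf_k$. By (2.2.2) the series converges in $W^{s,p}$. Because of the factors $w^k$, it also converges in $C^\infty(\Omega_\nu)$.

Suppose that $u\in L^p$ solves (0.1.1) in the sense of distributions. Then $\int f\wedge\Xi_k=\pm\int u\wedge\bar\partial\Xi_k$. Proposition 2.3.1 and Hölder's inequality give
$$\|u\|_{L^p}\ge c\,a_k\,r^Dk^{-(1+l)/p}=c\,j^{-2}k^{\,\mathsf e},\qquad \mathsf e=\frac{D-q}{2\nu}-\frac D{2\nu^2}-\frac lp-s .$$
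Since $D=l\nu-m$ and $l+q=m$, we have
$$\mathsf e\ge\frac l2-\frac{m+q+l}{2\nu}-\frac lp-s=s_\nu-s>0 .$$
Letting $j\to\infty$ gives a contradiction. ∎

**Remark 2.4.2.**

(i) The domain has to depend on $p$. On a fixed pseudoconvex domain of finite type, the subelliptic estimate and the Sobolev embedding give solvability in $L^p$ for $p>2$ close enough to $2$.

(ii) Diederich and Mazzilli [DM] found a related phenomenon, also on domains of finite type, for the extension of bounded holomorphic functions from subvarieties.

# 3 Upper bounds

In this chapter $\Omega$ is any domain satisfying (0.2.1)–(0.2.2), $z\in\mathbb C^n$, and $q=1$. Put $\delta=1-|F|^2$. In $\Omega$ this function is comparable to the distance to the boundary.

## 3.1 Weighted estimate

The function $\psi=-\log\delta+|z|^2$ is the potential of the Kähler metric
$$|\xi|_g^2=|\xi|^2+\frac{|F'\xi|^2}{\delta}+\frac{|\langle F'\xi,F\rangle|^2}{\delta^2}.\tag{3.1.1}$$
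The last two terms are the pull-back of the Poincaré metric of the unit ball by the proper map $F$. Hence $g$ is complete. We denote its distance by $\mathsf d$ and its balls by $B(z_0,R)$.

The next estimate is of a known type [B2, Del]. We include the proof.

**Proposition 3.1.1.** *Let $b\ge1$ and $a\ge C_0b^2$, with $C_0=C_0(n)$ large. Let $f\in C^\infty(\Omega)$ be a $\bar\partial$-closed $(0,1)$-form with $|f|\le\delta^{-a}$. Then (0.1.1) has a smooth solution $u$ such that, for all $z_0\in\Omega$,*
$$\int_\Omega|u|^2\delta^{2a}e^{-2b\,\mathsf d(z_0,\cdot)}\,dV\le C\int_\Omega e^{-2b\,\mathsf d(z_0,\cdot)}\,dV .\tag{3.1.2}$$

*Proof.* Identify $(0,j)$-forms with $(n,j)$-forms by multiplying by $dz$. Use the $L^2$ norms given by $g$ and the weight $e^{-2a\psi}\asymp\delta^{2a}$. Up to normalization,
$$\|u\|^2=\int|u|^2e^{-2a\psi}dV,\qquad\|f\|^2=\int|f|_g^2\,e^{-2a\psi}dV,\qquad |f|_g\le|f| .$$
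Since $g$ is complete, the Bochner–Kodaira–Nakano inequality
$$ca\|h\|^2\le\|\bar\partial h\|^2+\|\bar\partial^*h\|^2\tag{3.1.3}$$
holds for all $(n,1)$-forms $h$ in the domains of $\bar\partial$ and $\bar\partial^*$, with $c=c(n)$ [Dem, Ch. VIII].

So $\Box=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$ is invertible. Put $h=\Box^{-1}f$ and $u=\bar\partial^*h$. The form $\bar\partial^*\bar\partial h=f-\bar\partial u$ is closed and orthogonal to closed forms, so it vanishes. Thus $\bar\partial h=0$ and $\bar\partial u=f$. In particular $u$ is smooth.

The function $E=e^{-b\,\mathsf d(z_0,\cdot)}$ is bounded and satisfies $|dE|_g\le CbE$. So multiplication by $E$ preserves the two domains. Inequality (3.1.3) for $Eh$ gives
$$a\|Eh\|^2\le C\|Eu\|^2+Cb^2\|Eh\|^2 .$$
Also
$$\|Eu\|^2=\langle\bar\partial(E^2u),h\rangle\le\bigl(\|Ef\|+Cb\|Eu\|\bigr)\|Eh\| .$$
The constants in these two inequalities depend only on $n$. For $C_0$ large, the first gives $\|Eh\|\le Ca^{-1/2}\|Eu\|$. The second then gives $\|Eu\|\le C\|Ef\|$, which implies (3.1.2). ∎

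## 3.2 Canonical form

To pass from (3.1.2) to a pointwise bound, we compare a sublevel set with a polydisc inside it. Let $\mathbb D$ be the unit disc.

**Proposition 3.2.1.** *Let $m\ge2$ and $0<\varepsilon<\frac12$. Let $H$ be a holomorphic map from the unit ball of $\mathbb C^m$ to $\mathbb C^N$, with $H(0)=0$ and $|H|\le C_1$. For $t>0$ put $A=t^{-\varepsilon}$, and let $X$ be the component of $\{|\zeta|<\frac12,\ |H|<3At\}$ containing $0$.*

*If $t\le t_0$, there is an injective holomorphic map*
$$\Psi:\mathbb D^m\to\{|\zeta|<\tfrac12,\ |H|\le t/2\},\qquad\Psi(0)=0,$$
*such that $J=\inf|\det\Psi'|$ satisfies*
$$\operatorname{mes}X\le CA^{2m+2}\,t^{-2(m-1)}J^2 .\tag{3.2.1}$$
*The constants $t_0$ and $C$ depend only on $m,N,C_1,\varepsilon$.*

*Proof.* Adding zero components, we may assume $N\ge m$. After unitary changes of variables,
$$H(\zeta)=(\sigma_1\zeta_1,\dots,\sigma_m\zeta_m,0,\dots,0)+O(|\zeta|^2),\qquad C\ge\sigma_1\ge\dots\ge\sigma_m\ge0 .$$
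Put $\gamma=\sigma_{m-1}$. Since $\operatorname{mes}X\le C$, estimate (3.2.1) holds whenever
$$J\ge cA^{-3}t^{m-1}.\tag{3.2.2}$$

*Singular zone: $\gamma\le At^{1/2}$.* Take the polydisc with radii $ct$ in the first $m-2$ variables and $cA^{-1}t^{1/2}$ in the last two. If $c$ is small, then $|H|\le t/2$ on it. Its linear parametrization satisfies (3.2.2).

*Regular zone: $\gamma>At^{1/2}$.* Note that here $At/\gamma<\gamma/A$. Put
$$\xi_j=H_j(\zeta)/\sigma_j\quad(j<m),\qquad y=\zeta_m .$$
The differential of $\zeta\mapsto(\xi,y)$ differs from the identity by at most $C|\zeta|/\gamma$. So $(\xi,y)$ are coordinates on a ball $|\zeta|<c\gamma$, and the differentials of this map and its inverse are bounded. Their range contains a polydisc $\Delta$ centred at $0$ with all radii equal to $2c_1\gamma$.

On this ball, the differentials of $H_m,\dots,H_N$ are $O(\gamma)$. Let $h(y)$ be the restriction of $(H_m,\dots,H_N)$ to $\xi=0$. Since $\gamma\le\sigma_j$ for $j<m$, we obtain the canonical form
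$$|H|^2\asymp\sum_{j<m}\sigma_j^2|\xi_j|^2+|h(y)|^2\qquad\text{in }\Delta .\tag{3.2.3}$$

Let $r$ be the largest number not exceeding $c_1\gamma A^{-3}$ such that $|h|\le c_2t$ for $|y|\le r$. Let $\Psi$ parametrize, linearly in $(\xi,y)$, the polydisc
$$\{|\xi_j|<c_2t/\sigma_j,\ |y|<r\}\subset\Delta .$$
For small $c_2$ we have $|H|\le t/2$ on it, and
$$J\asymp\frac{r\,t^{m-1}}{\sigma_1\cdots\sigma_{m-1}} .\tag{3.2.4}$$
If $r=c_1\gamma A^{-3}$, then (3.2.2) follows from $\sigma_1\cdots\sigma_{m-1}\le C\gamma$.

Suppose instead that $r<c_1\gamma A^{-3}$. Then $\max_{|y|\le r}|h|=c_2t$. Put $R=A^2r<c_1\gamma/A$. Since $h(0)=0$, the Schwarz lemma gives
$$\max_{|y|\le R}|h|\ge c_2A^2t .$$
Let $T$ be the Taylor polynomial of $h$ of degree $K=\lceil2/\varepsilon\rceil$. By Cauchy's estimates, $|h-T|\le CA^{-K}\le t$ for $|y|\le R$.

Any path in this disc from $0$ to the circle $|y|=R$ contains points $y_i$ with $|y_i|=iR/K$, $0\le i\le K$. These points are $R/K$-separated, so Lagrange interpolation gives
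$$\max_{|y|\le R}|T|\le C_K\max_i|T(y_i)| .$$
Hence, for small $t$, every such path contains a point where $|h|\ge cA^2t$.

On the other hand, in $X\cap\Delta$ we have $|\xi_j|<3At/\sigma_j$, and $|h(y)|\le CAt$ by (3.2.3). So, for small $t$, a path in $X$ starting at $0$ cannot reach the boundary of the polydisc
$$\{|\xi_j|<3At/\sigma_j,\ |y|<R\}\Subset\Delta .$$
Thus $X$ lies in this polydisc. By (3.2.4), $\operatorname{mes}X\le CA^{2m+2}J^2$. ∎

## 3.3 Pointwise estimate

**Proposition 3.3.1.** *For every $\varkappa>\frac12(n-2)$ there is $a_0$ with the following property. If $a\ge a_0$ and $f\in C^\infty(\Omega)$ is a $\bar\partial$-closed $(0,1)$-form with $|f|\le\delta^{-a}$, then (0.1.1) has a smooth solution with $|u|\le C\delta^{-a-\varkappa}$.*

*Proof.* Fix a small $\varepsilon>0$. Put $b=(m+2)/\varepsilon$ and $a_0=C_0b^2$, and take $u$ from Proposition 3.1.1. On a fixed Euclidean ball centred at $0$, the Bochner–Martinelli formula gives
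$$|U(0)|\le C\bigl(\|U\|_{L^2}+\|\bar\partial U\|_{L^\infty}\bigr).\tag{3.3.1}$$
This bounds $u$ on compact subsets of $\Omega$. It remains to consider points $z_0$ where $t=\delta(z_0)^{1/2}$ is small. Put $A=t^{-\varepsilon}$.

*Step 1. Coordinates.* Let
$$G=F-F(z_0),\qquad \ell=\langle G,F(z_0)\rangle,\qquad\text{so that}\qquad \delta=t^2-2\operatorname{Re}\ell-|G|^2 .\tag{3.3.2}$$
We have $\partial\ell(z_0)=\partial|F|^2(z_0)$, which is bounded away from zero by (0.2.2). So $\ell$ can be completed to holomorphic coordinates $(\zeta,\ell)$ centred at $z_0$, with range $\{|\zeta|<1,\ |\ell|<c\}$ and with bounds independent of $z_0$. Let $H(\zeta)$ be the restriction of $G$ to $\ell=0$. Then
$$|G-H(\zeta)|\le C|\ell| .\tag{3.3.3}$$
Take $X$, $\Psi$, $J$ from Proposition 3.2.1.

*Step 2. Volume of a metric ball.* Let $z\in B(z_0,\log A)$, and put $\Phi=1-\langle F(z),F(z_0)\rangle=t^2-\ell(z)$. The hyperbolic cosine of the Poincaré distance between $F(z)$ and $F(z_0)$ equals $|\Phi|/(t\,\delta(z)^{1/2})$. Hence
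$$|\Phi|^2\le A^2t^2\delta(z).$$
By (3.3.2) we also have $2\operatorname{Re}\Phi=t^2+\delta(z)+|G(z)|^2$. Together these give
$$|\Phi|\le2A^2t^2,\qquad|G(z)|\le2At,\qquad|\ell(z)|\le3A^2t^2 .\tag{3.3.4}$$

The Euclidean diameter of $B(z_0,\log A)$ tends to $0$ with $t$, uniformly in $z_0$. Otherwise a Hausdorff limit of the closures of such balls would be a non-trivial continuum in a fibre of $F$. But a fibre that meets $\overline\Omega$ is a compact analytic set, hence finite.

So the ball lies in our coordinate patch. By (3.3.3) and (3.3.4), its projection to the variables $\zeta$ is a connected subset of $\{|\zeta|<\frac12,\ |H|<3At\}$ containing $0$. This projection therefore lies in $X$, and
$$\int_\Omega e^{-2b\,\mathsf d(z_0,\cdot)}dV\le CA^4t^4\operatorname{mes}X+CA^{-2b}\le CA^4t^4\operatorname{mes}X .\tag{3.3.5}$$
The last step uses $A^{-2b}=t^{2m+4}$ and $\operatorname{mes}X\ge ct^{2m}$.

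*Step 3. Conclusion.* In the coordinates $(\zeta,\ell)$ define
$$\widetilde\Psi(\lambda',\lambda_n)=\bigl(\Psi(\lambda'),\ t^2\lambda_n/10\bigr),\qquad(\lambda',\lambda_n)\in\mathbb D^n .$$
By (3.3.2) and (3.3.3), on its image we have $|G|\le t$, $|\ell|\le t^2$ and $\delta\asymp t^2$.

Cauchy's estimates on $\frac12\mathbb D^n$ bound the differentials of $\widetilde\Psi$, $G\circ\widetilde\Psi$ and $\ell\circ\widetilde\Psi$ by $C$, $Ct$ and $Ct^2$ respectively. Since $\langle dF,F\rangle=d\ell+\langle dG,G\rangle$, formula (3.1.1) shows that $\widetilde\Psi(\frac12\mathbb D^n)\subset B(z_0,C)$.

The map $\widetilde\Psi$ is injective, and its real Jacobian is at least $ct^4J^2$. Apply (3.3.1) to $u\circ\widetilde\Psi$, and then use (3.1.2), (3.3.5) and (3.2.1):
$$\delta(z_0)^{2a}|u(z_0)|^2\le C+\frac{C}{t^4J^2}\int_{B(z_0,C)}|u|^2\delta^{2a}\,dV\le CA^{2m+6}\,t^{-2(m-1)} .$$
The right-hand side equals $C\delta(z_0)^{-(n-2)-(n+2)\varepsilon}$. Choose $\varepsilon$ so that $n-2+(n+2)\varepsilon\le2\varkappa$. ∎

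## 3.4 Main theorem

**Theorem 3.4.1.** *Let $\Omega$ satisfy (0.2.1)–(0.2.2), and let $s>\frac12(n-2)$. For every $\bar\partial$-closed $(0,1)$-form $f\in C^s(\overline\Omega)$, equation (0.1.1) has a solution $u\in C(\overline\Omega)$.*

*Proof.* Decreasing $s$, we may assume that it is not an integer. Fix $\varkappa\in(\frac12(n-2),s)$.

*Step 1. Harmonic coefficients.* Extend $f=\sum f_j\,d\bar z_j$ to a compactly supported $C^s$ form on $\mathbb C^n$. Let $u_0$ be the Newtonian potential solving
$$\Delta u_0=4\sum_j\frac{\partial f_j}{\partial z_j}.$$
By Schauder's estimates, $u_0\in C^{s+1}(\overline\Omega)$.

The form $\tilde f=f-\bar\partial u_0$ belongs to $C^s(\overline\Omega)$ and is closed. Its coefficients are harmonic in $\Omega$, because $\partial f_i/\partial\bar z_j=\partial f_j/\partial\bar z_i$ there. Interior estimates for harmonic functions give
$$|\nabla^j\tilde f|\le C_j(1+\delta^{s-j})\qquad\text{for all }j.$$

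*Step 2. Differentiation and integration.* Let $T_\tau z=e^{-\tau}z$ and $\mathcal L=-\frac d{d\tau}T_\tau^*\big|_{\tau=0}$. Both $T_\tau^*$ and $\mathcal L$ commute with $\bar\partial$. By (0.2.2),
$$\delta(T_\tau z)\ge c\min(\tau,1)\qquad(z\in\overline\Omega,\ \tau\ge0).$$
Choose an integer $K$ with $K-s\ge a_0$. The closed form $(1+\mathcal L)^K\tilde f$ is $O(\delta^{s-K})$. Proposition 3.3.1 gives a smooth $v$ with
$$\bar\partial v=(1+\mathcal L)^K\tilde f,\qquad|v|\le C\delta^{s-K-\varkappa}.$$
Put
$$u_1=\frac1{(K-1)!}\int_0^\infty\tau^{K-1}e^{-\tau}\,T_\tau^*v\,d\tau .$$
The integrand is $O(\tau^{s-\varkappa-1})$ as $\tau\to0$, uniformly on $\overline\Omega$. By dominated convergence, $u_1\in C(\overline\Omega)$.

Finally, $e^{-\tau}T_\tau^*(1+\mathcal L)^K\tilde f=(-d/d\tau)^K\bigl(e^{-\tau}T_\tau^*\tilde f\bigr)$. Integrating by parts $K$ times gives $\bar\partial u_1=\tilde f$ in $\Omega$. Take $u=u_0+u_1$. ∎

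Combining this with Theorem 2.4.1 for $q=1$, $p=\infty$ and large $\nu$, we obtain the exact threshold.

**Corollary 3.4.2.** *Let $n\ge3$. Consider the statement: on every domain satisfying (0.2.1)–(0.2.2), every $\bar\partial$-closed $(0,1)$-form of class $C^s(\overline\Omega)$ admits a bounded solution of (0.1.1). This statement is true for $s>\frac12(n-2)$ and false for $0\le s<\frac12(n-2)$.*

We have proved optimality only in this case. We leave the following questions open.

**Problem 3.4.3.**

(i) Does Theorem 3.4.1 hold on every pseudoconvex domain of finite type?

(ii) Is the loss $(n-1-q)(\frac12-\frac1p)$ the largest possible when $q\ge2$ or $p<\infty$?

(iii) Does finite type imply $L^p$ estimates for (0.1.1) when $1\le p<2$?

# 4 Bergman and Szegő projections

Unlike the equation (0.1.1), these projections can fail for all $p\ne2$ on a single domain of finite type. Let
$$\Omega^\circ=\{|w|^2+\phi(z)<1\}\subset\mathbb C^3,\qquad\phi=|z_1z_2^2|^2+|z_1|^8+|z_2|^8 .$$
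It satisfies (0.2.1)–(0.2.2). Herbort [Her] used a domain of this kind to exhibit a logarithmic factor in the growth of the Bergman kernel. Testing a projection on a single monomial is also a known device; see [Z].

## 4.1 Calculations

Let $e_k=z_2w^k$. Here $\|\cdot\|_p$ denotes either the norm of $L^p(\Omega^\circ)$ or the norm of $L^p(\partial\Omega^\circ)$ with surface measure.

**Proposition 4.1.1.** *Let $2<p<\infty$ and $\frac1p+\frac1{p'}=1$. In both cases, for large $k$,*
$$\frac{\|e_k\|_p\|e_k\|_{p'}}{\|e_k\|_2^2}\ge\frac{c\,k^{\frac18(\frac12-\frac1p)}}{\log k}.\tag{4.1.1}$$

*Proof.* For $1<\mathsf p<\infty$, integration in $w$ gives
$$\|e_k\|^{\mathsf p}_{L^{\mathsf p}(\Omega^\circ)}=\frac{2\pi}{k\mathsf p+2}\int|z_2|^{\mathsf p}(1-\phi)_+^{k\mathsf p/2+1}\,dV(z).$$
By the coarea formula, surface measure is comparable to $dV(z)\,d\arg w$. So
$$\|e_k\|^{\mathsf p}_{L^{\mathsf p}(\partial\Omega^\circ)}\asymp\int|z_2|^{\mathsf p}(1-\phi)_+^{k\mathsf p/2}\,dV(z).$$

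Substitute $z=k^{-1/8}\zeta$ and put $\mu=k^{1/4}$. Then
$$k\phi=\mu|\zeta_1|^2|\zeta_2|^4+|\zeta_1|^8+|\zeta_2|^8 .$$
The powers of $k$ in front of the integrals cancel in (4.1.1). So it suffices to estimate $I_p^{1/p}I_{p'}^{1/p'}/I_2$, where $I_{\mathsf p}$ is the resulting integral of $|\zeta_2|^{\mathsf p}$ with respect to $\zeta$. Its weight is bounded below where $k\phi\le3$. For $\mathsf p=2$ the weight is at most $e^{-k\phi}$.

Integrating first in $\zeta_1$, we get
$$I_2\le C\int|\zeta_2|^2\min\bigl(1,\mu^{-1}|\zeta_2|^{-4}\bigr)e^{-|\zeta_2|^8}\,dV(\zeta_2)\le C\mu^{-1}\log\mu .$$

The lower bounds come from the two ends of the leaves $\zeta_1\zeta_2^2=\mathrm{const}$:

- the region $\{|\zeta_1|\le\mu^{-1/2},\ \frac12\le|\zeta_2|\le1\}$ gives $I_p\ge c\mu^{-1}$;
- the region $\{|\zeta_1|\le1,\ |\zeta_2|\le\mu^{-1/4}\}$ gives $I_{p'}\ge c\mu^{-(p'+2)/4}$.

The quotient is therefore at least $c\mu^{1/4-1/(2p)}/\log\mu$. ∎

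## 4.2 Main theorem

**Theorem 4.2.1.** *For $1<p<\infty$, $p\ne2$, neither the Bergman projection nor the Szegő projection of $\Omega^\circ$ is bounded on $L^p$.*

*Proof.* Let $\Pi$ be either projection. The torus acts on $\Omega^\circ$ by rotating the coordinates, and it preserves both measures. Let $Q_k$ be the average over this action against the character of $e_k$. It is an orthogonal projection in $L^2$ that commutes with $\Pi$, and it is a contraction in $L^p$.

The domain is complete Reinhardt, so the only holomorphic functions with this character are the multiples of $e_k$. Hence
$$Q_k\Pi u=\frac{\langle u,e_k\rangle}{\|e_k\|_2^2}\,e_k .$$
The $L^p$ norm of this operator is the left-hand side of (4.1.1). That expression is symmetric in $p$ and $p'$, and it tends to infinity with $k$. ∎

# Bibliography

[BS] D. Barrett, S. Şahutoğlu. Irregularity of the Bergman projection on worm domains in $\mathbb C^n$. Michigan Math. J. 61 (2012).

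[B1] B. Berndtsson. A smoothly bounded pseudoconvex domain in $\mathbb C^2$ where $L^\infty$ estimates for $\bar\partial_b$ don't hold. Ark. Mat. 31 (1993).

[B2] B. Berndtsson. Uniform estimates with weights for the $\bar\partial$-equation. J. Geom. Anal. 7 (1997).

[Ca] D. Catlin. Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains. Ann. of Math. 126 (1987).

[CNS] D.-C. Chang, A. Nagel, E. M. Stein. Estimates for the $\bar\partial$-Neumann problem in pseudoconvex domains of finite type in $\mathbb C^2$. Acta Math. 169 (1992).

[CD] P. Charpentier, Y. Dupain. Estimates for the Bergman and Szegő projections for pseudoconvex domains of finite type with locally diagonalizable Levi form. Publ. Mat. 50 (2006).

[Cu] A. Cumenge. Sharp estimates for $\bar\partial$ on convex domains of finite type. Ark. Mat. 39 (2001).

[DA] J. P. D'Angelo. Real hypersurfaces, orders of contact, and applications. Ann. of Math. 115 (1982).

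[Del] H. Delin. Pointwise estimates for the weighted Bergman projection kernel in $\mathbb C^n$, using a weighted $L^2$ estimate for the $\bar\partial$ equation. Ann. Inst. Fourier 48 (1998).

[Dem] J.-P. Demailly. *Complex Analytic and Differential Geometry.* Online book.

[DFF] K. Diederich, B. Fischer, J. E. Fornæss. Hölder estimates on convex domains of finite type. Math. Z. 232 (1999).

[DF] K. Diederich, J. E. Fornæss. Pseudoconvex domains with real-analytic boundary. Ann. of Math. 107 (1978).

[DM] K. Diederich, E. Mazzilli. Extension and restriction of holomorphic functions. Ann. Inst. Fourier 47 (1997).

[FK] C. Fefferman, J. J. Kohn. Hölder estimates on domains of complex dimension two and on three dimensional CR manifolds. Adv. Math. 69 (1988).

[FKM] C. Fefferman, J. J. Kohn, M. Machedon. Hölder estimates on CR manifolds with a diagonalizable Levi form. Adv. Math. 84 (1990).

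[FoS] J. E. Fornæss, N. Sibony. On $L^p$ estimates for $\bar\partial$. Proc. Sympos. Pure Math. 52, Part 3 (1991).

[FuS] S. Fu, E. J. Straube. Semi-classical analysis of Schrödinger operators and compactness in the $\bar\partial$-Neumann problem. J. Math. Anal. Appl. 271 (2002).

[GL] H. Grauert, I. Lieb. Das Ramirezsche Integral und die Lösung der Gleichung $\bar\partial f=\alpha$ im Bereich der beschränkten Formen. Rice Univ. Studies 56 (1970).

[GSS] D. Grundmeier, L. Simon, B. Stensønes. Sup-norm estimates for $\bar\partial$. Pure Appl. Math. Q. 18 (2022).

[Hen] G. M. Henkin. Integral representation of functions in strictly pseudoconvex domains and applications to the $\bar\partial$-problem. Mat. Sb. 82 (1970).

[Her] G. Herbort. Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\mathbb C^3$ of finite type. Manuscripta Math. 45 (1983).

[Hö] L. Hörmander. $L^2$ estimates and existence theorems for the $\bar\partial$ operator. Acta Math. 113 (1965).

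[I] V. Ivrii. Multidimensional magnetic Schrödinger operator. II. Non-full-rank case. arXiv:math/0510328.

[Ke] N. Kerzman. Hölder and $L^p$ estimates for solutions of $\bar\partial u=f$ in strongly pseudoconvex domains. Comm. Pure Appl. Math. 24 (1971).

[Koe] K. Koenig. On maximal Sobolev and Hölder estimates for the tangential Cauchy–Riemann operator and boundary Laplacian. Amer. J. Math. 124 (2002).

[Koh] J. J. Kohn. Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions. Acta Math. 142 (1979).

[MS] J. D. McNeal, E. M. Stein. Mapping properties of the Bergman projection on convex domains of finite type. Duke Math. J. 73 (1994).

[NRSW] A. Nagel, J.-P. Rosay, E. M. Stein, S. Wainger. Estimates for the Bergman and Szegő kernels in $\mathbb C^2$. Ann. of Math. 129 (1989).

[R] R. M. Range. Integral kernels and Hölder estimates for $\bar\partial$ on pseudoconvex domains of finite type in $\mathbb C^2$. Math. Ann. 288 (1990).

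[S] N. Sibony. Un exemple de domaine pseudoconvexe régulier où l'équation $\bar\partial u=f$ n'admet pas de solution bornée pour $f$ bornée. Invent. Math. 62 (1980).

[Z] Y. E. Zeytuncu. $L^p$ regularity of weighted Bergman projections. Trans. Amer. Math. Soc. 365 (2013).
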